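\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\opR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Infinitely Renormalizable Interval Maps]{An Open Set of Infinitely Renormalizable Interval Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic maps are dense among smooth maps of the interval. The question is more delicate when the turning points are given by power laws of non-integer order. In this article we show that density of hyperbolicity fails for weakly symmetric turning points, those with the same order but possibly different coefficients on the two sides. We construct an open set of maps with three such turning points, all of which are infinitely renormalizable. The reason is that the renormalization operator has an attracting fixed point. The main technical ingredient is the control of the way in which the critical relations of a critically finite map unfold.
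\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

An interval map is hyperbolic if its critical points are attracted to periodic attractors and the map is expanding outside their basins. Whether such maps are dense is the real form of a question of Fatou, and it is part of Smale's eleventh problem \cite{S}. The answer is positive in the $C^1$ topology \cite{J}, in the quadratic family \cite{GS,L1}, for smooth unimodal maps \cite{K1}, and for smooth maps in general \cite{KSS}.

Beyond the $C^1$ case these results depend on holomorphic extensions, and so on the critical points having integer order. The maps which are derived from flows have power law singularities of arbitrary real order, and there is no reason for the two sides of such a singularity to match. Much less is known about them; see the discussions in \cite{KS,LSS}. The recent preprint \cite{X} treats density of hyperbolicity in the unimodal family $|x|^\ell+c$. As far as we know, the question has been open for multimodal maps with power law turning points.

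Let $\ell=(\ell_0,\ell_1,\ell_2)$ with $\ell_i>1$, and let $4\le k\le\infty$. The space $\TT^k_\ell$ consists of the maps $f:[0,1]\to[0,1]$ with three turning points $c_0<c_1<c_2$ which are $C^k$ with nonzero derivative elsewhere, and which near $c_i$ satisfy
\[
\phi_i\circ f(x)=|\psi_i(x)|^{\ell_i}.
\]
Here $\phi_i$ is a local $C^k$ diffeomorphism, and $\psi_i$ is a local homeomorphism which vanishes at $c_i$ and is a $C^k$ diffeomorphism on each closed side of $c_i$. These maps are $C^1$. Their turning points are {\it weakly symmetric} in the terminology of \cite{KS,OS}. A map $\tilde f$ is close to $f$ if it is $C^k$--close to $f$ away from the turning points and, near each of them, $\tilde f=\phi\circ f\circ\psi$, where $\phi$ is $C^k$--close to the identity and $\psi$ is $C^k$--close to the identity on each side of the turning point of $\tilde f$.

An infinitely renormalizable map is not hyperbolic, but one expects to destroy it by a small perturbation. A perturbation moves the critical values, and each renormalization magnifies this displacement. For analytic maps with quadratic critical points and bounded combinatorics this is a theorem: the renormalization operator has one unstable direction for each critical point \cite{L2,Sm}. We show that for power laws there may be no unstable direction at all.

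\begin{mainthm}
There is a nonempty open set of exponents $\ell$ such that, for every $4\le k\le\infty$, the space $\TT^k_\ell$ contains a nonempty open set of infinitely renormalizable maps. The three turning points of these maps belong to one minimal Cantor set. In particular, hyperbolic maps are not dense in $\TT^k_\ell$.
\end{mainthm}

The exponents can be taken arbitrarily close to $(2,1,1)$. The perturbations may move all three critical values independently and may change the coefficients on both sides of each turning point. The proof needs these coefficients to be different. We do not decide whether the same phenomenon occurs when the $\psi_i$ are required to be smooth across $c_i$.

The renormalization operator is defined in \S\ref{prelim}. It preserves six numbers: the three exponents, and the three ratios between the coefficients on the two sides of a turning point. The role of such a ratio as a modulus is known from \cite{MO}.

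In \S\ref{relations} we find a critically finite map whose critical relations unfold in a very degenerate way. The starting point is an explicit map for which transversality, in the sense of \cite{LSS}, fails. It has two renormalization intervals, like the non-rigid piecewise linear maps of \cite{K2}. Further degeneracy is created by balancing two long passages near a repelling point against each other. This technique is used in \cite{MW} to prescribe the position of the critical point of a renormalized Lorenz map; compare also the moduli of \cite{P}.

The example is constructed in \S\ref{construc}. Close to the critically finite map there are renormalization fixed points of large period, as in \cite{EEW}. The idea is that only the first six coefficients of the characteristic function of the linearized operator are large, and that the six invariants can be used to make them vanish. The use of several parameters to control the multipliers of a return map is familiar from the theory of homoclinic tangencies \cite{GST}. The passage from analytic to $C^4$ maps is made with two norms, as is usual in renormalization theory \cite{FMP}. The proofs use none of the results quoted in this introduction.

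\section{Renormalization and Preliminaries}\label{prelim}

\subsection{Triples}

Indices $i$ are taken modulo $3$. Let $X_0,X_1,X_2$ be copies of $\R$. Given $\rho_i,\ell_i>0$ with $\ell_0\ell_1\ell_2>1$, put
\[
P_i(x)=\begin{cases}x^{\ell_i},&x\ge0,\\ (-x/\rho_i)^{\ell_i},&x\le0.\end{cases}
\]
Let $K_i\subset X_i$ be compact intervals containing $0$ in their interior. They will be fixed in \S\ref{relations}. A {\it triple} consists of three maps
\[
f_i=g_i^{-1}\circ P_i\circ\psi_i:K_i\to\operatorname{int}K_{i+1}.
\]
Here $g_i$ is a diffeomorphism on $K_{i+1}$ with $g_i'(0)=\sigma_i$, where $(\sigma_0,\sigma_1,\sigma_2)=(1,1,-1)$. The map $\psi_i$ is a diffeomorphism on each side of $0$, with $\psi_i(0)=0$ and $\psi_i'(0\pm)=1$. We regard the triple as one map $f$ on the disjoint union of the $K_i$ and write $F=f_2\circ f_1\circ f_0$.

The triple is {\it standard} if $\psi_i=\id$ and $g_i(z)=a_i+\sigma_iz$. Standard triples are parametrized by $p=(a,\rho,\ell)\in\R^9$. We will also differentiate in the directions $\kappa_i$ given by
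\[
g_i(z)=a_i+\sigma_iz+\kappa_iz^2 .
\]
The {\it $a$--space} is the space of variations of $a$. The six-dimensional space of variations of $(a,\kappa)$ is denoted by $E$. A dot denotes a first order variation, and $\xi h$ denotes the derivative of a function $h$ along a vector field $\xi$.

The {\it elementary branches} of $f_i^{-1}$ are
\[
b_i^+=\psi_i^{-1}\circ g_i^{1/\ell_i},\qquad b_i^-=\psi_i^{-1}\circ\bigl(-\rho_i\,g_i^{1/\ell_i}\bigr).
\]
They are defined only where $g_i>0$. A {\it branch} is a composition of elementary branches. A branch which is defined at a point continues to all nearby triples.

\subsection{Renormalization}

For each $i$ choose a branch $\mathbf B_i$ of length $N_i\ge1$ from a neighborhood of $0\in X_{i+1}$ to $X_{i+1}$. Put $G_i=g_i\circ\mathbf B_i$ and assume that $G_i'(0)$ has the sign $\sigma_i$. Since $\ell_0\ell_1\ell_2\ne1$, there are unique $s_i>0$ with
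\begin{equation}\label{scales}
|G_i'(0)|\,s_{i+1}=s_i^{\ell_i}.
\end{equation}
The {\it renormalization} $\opR f=\hat f$ has the same $\rho$ and $\ell$ as $f$, and is given by
\begin{equation}\label{ren}
\hat g_i(z)=s_i^{-\ell_i}G_i(s_{i+1}z),\qquad \hat\psi_i(x)=\psi_i(s_ix)/s_i .
\end{equation}
Let $B_{i,j}$, $0\le j\le N_i$, be the composition of the first $j$ elementary branches of $\mathbf B_i$.

\begin{lem}\label{cantor}
Let $\mathcal V$ be a set of triples with $\opR\mathcal V\subset\mathcal V$. Assume for all $f\in\mathcal V$ that the maps $z\mapsto B_{i,j}(s_{i+1}z)$ send $K_{i+1}$ into $\bigcup K_l$ with derivative at most $\frac12$ in absolute value, and that for $j\ge1$ their images avoid $\bigcup s_lK_l$. Then every $f\in\mathcal V$ is infinitely renormalizable, and its turning points belong to a Cantor set on which $f$ is conjugate to an adding machine.
\end{lem}

\begin{proof}
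For $x\in K_i$ and $z=\hat f_i(x)$ we have
\[
P_i\psi_i(s_ix)=s_i^{\ell_i}\hat g_i(z)=g_i(\mathbf B_i(s_{i+1}z)).
\]
Hence $f(s_ix)=\mathbf B_i(s_{i+1}z)$, and $\hat f$ is the rescaled first return map to $\bigcup s_lK_l$. The intervals $B_{i,j}(s_{i+1}K_{i+1})$ are pairwise disjoint, because they are distinguished by the time and the place of their first entry into $\bigcup s_lK_l$. Each is mapped into the next one in a cyclic order.

In the same way, the maps $z\mapsto B_{i,j}(s_{i+1}z)$ turn a cycle of disjoint intervals of $\hat f$ into one of $f$, with at least twice as many intervals and at most half the maximal length. By induction $f$ has a nested sequence of cycles of disjoint intervals, all containing the turning points, whose periods tend to infinity and whose lengths tend to zero.
\end{proof}

\subsection{Landing functions}

Let $\beta\in X_0$ be a repelling fixed point of $F$ whose orbit avoids the turning points, and let $B$ be a branch from a neighborhood of $\beta$ to $X_{i+1}$. The function
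\[
h=g_i(B(\beta))
\]
is called a {\it landing function for $f_i$ based at $\beta$}. It is an analytic function of $(p,\kappa)$. It vanishes exactly when the critical value $f_i(0)$ equals $B(\beta)$.

\section{The Unfolding of the Critical Relations}\label{relations}

We start with standard triples of exponents $\ell=(2,1,1)$. Write
\[
q=1/\rho_1,\qquad \delta=\rho_2,\qquad r=\rho_0\rho_2,\qquad c=a_1-\delta a_2,
\]
and
\[
T(x)=g_1(-\delta g_2(x))=c+\delta x,\qquad T_+(x)=g_1(g_2(x))=a_1+a_2-x .
\]
We use four branches of $F^{-1}$:
\[
\begin{aligned}
L&=b_0^-b_1^-b_2^-=-\rho_0\sqrt{a_0-T/q},& R&=b_0^+b_1^-b_2^-=\sqrt{a_0-T/q},\\
M&=b_0^+b_1^+b_2^-=\sqrt{a_0+T},& S&=b_0^+b_1^+b_2^+=\sqrt{a_0+T_+}.
\end{aligned}
\]
Given $0<u_1<u_2<u_3<u_4$ with
\begin{equation}\label{u3}
u_3^2-u_2^2=\delta u_3+ru_1,
\end{equation}
define $a$ by
\begin{equation}\label{aofu}
(q+1)a_0=qu_1^2+u_2^2,\quad a_0+c=u_2^2+ru_1,\quad (1+\delta)a_2=u_4^2+u_3-a_0-c .
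\end{equation}
With $\beta=-\rho_0u_1$ these equations say that
\[
L(\beta)=\beta,\qquad M(\beta)=u_2,\qquad M(u_3)=u_3,\qquad S(u_3)=u_4 .
\]
The logarithms of the multipliers of $F$ at $\beta$ and $u_3$ are
\[
\chi_L=\log(2qu_1/r),\qquad \chi_M=\log(2u_3/\delta).
\]
If $2qu_1>r$, then $(u_1,u_2,u_4)$ can be used as coordinates in place of $a$. Consider the landing functions
\[
h_0=g_0(b_1^-b_2^+(u_3)),\qquad h_1=g_1(b_2^-b_0^-b_1^+b_2^-(\beta)),\qquad h_2=g_2(S(u_3)).
\]
They continue to all nearby triples, with $\beta$ and $u_3$ the fixed points of $L$ and $M$. For the triples above they are
\[
\begin{aligned}
h_0&=a_0-T_+(u_3)/q=H_0/q,& H_0&=qu_1^2+u_2^2-u_4^2,\\
h_1&=T(-\rho_0u_2)=\tfrac{q(u_2-u_1)}{q+1}H_1,& H_1&=u_1+u_2-r(1+1/q),\\
h_2&=a_2-u_4=\tfrac{u_4-u_3}{1+\delta}H_2,& H_2&=u_3+u_4-1-\delta .
\end{aligned}
\]
Let $\xi$ be the vector field in the $a$--space defined by $\xi h_1=\xi h_2=0$ and $\xi a_2=1$. The proof of the next lemma shows that it is well defined.

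\begin{lem}\label{model}
There is a triple $p_0$ of this form with $\rho_0>1$ at which $h_0=h_1=h_2=\xi h_0=0$ and the following hold.
\begin{enumerate}
\item Any two of the $dh_i$ are independent on the $a$--space. Moreover, $\partial h_1/\partial a_0\ne0$ and $\xi\chi_L>0>\xi\chi_M$.
\item The functions $h_0,h_1,h_2,\xi h_0,\rho_0,\chi_L,\ell_0,\ell_1,\ell_2$ are coordinates on $\R^9$ near $p_0$.
\item The branches $L,R,M$ are contractions of $J=[\beta,u_3]$ into itself.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $H_0=H_1=H_2=0$ and $2qu_1>r$. Note that $2u_2>r$ and $u_3>\delta$. By \eqref{u3}, in the coordinates $(u_1,u_2,u_4)$,
\[
dH_0=2(qu_1,u_2,-u_4),\quad dH_1=(1,1,0),\quad dH_2=\Bigl(\tfrac{r}{2u_3-\delta},\tfrac{2u_2}{2u_3-\delta},1\Bigr).
\]
These forms are pairwise independent. The common kernel of the last two is spanned by
\[
(\dot u_1,\dot u_2,\dot u_3,\dot u_4)=(1,-1,-\nu,\nu),\qquad \nu=\frac{2u_2-r}{2u_3-\delta}>0 .
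\]
Along this vector $\dot a_2=\dot u_4>0$, so it is a positive multiple of $\xi$. This gives the signs in (1). If only $a_0$ varies, with $\dot a_0=1$, then \eqref{aofu} gives $(2qu_1-r)\dot u_1=q$ and $2u_2\dot u_2=1-r\dot u_1$. Hence $\dot u_1+\dot u_2>0$, and (1) follows.

The function $\xi h_0$ is a positive multiple of
\[
\Phi=qu_1-u_2-\nu u_4 .
\]
Equation \eqref{u3} and the functions $H_0,H_1,\Phi$ are homogeneous in $(u,r,\delta)$, and $H_2=0$ only fixes the scale. So we may put $u_1=1$ and $u_2=x$. Prescribe $2qu_1/r=8/3$ and $\epsilon=\delta/r=1/\rho_0$. Then $H_1=0$ gives $r=x+\frac14$ and $q=\frac43r$, and $H_0=0$ gives $u_4^2=x^2+q$. The equations are regular at $\epsilon=0$, where $u_3=x+\frac12$ and
\[
\Phi=\frac{x+1}{3}-\frac{(x-\frac14)w}{2},\qquad w^2=\frac{u_4^2}{u_3^2}=1+\frac{x+\frac14}{3(x+\frac12)^2}.
\]
On $[2,3]$ we have $1<w<1.06$ and $|w'|\le x/(6(x+\frac12)^3)$. Therefore
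\[
\Phi(2)>0>\Phi(3),\qquad \Phi'\le\tfrac13-\tfrac12+\tfrac1{30}<0 .
\]
So $\Phi$ has a simple zero, which persists for small $\epsilon>0$. This defines $p_0$. For given $\rho_0$ and $\chi_L$ the four equations were solved one after the other, each with nonzero derivative. This proves (2).

On $J$ we have $g_2>0$, $T>0$ and $a_0-T/q\ge(u_4^2-u_3^2)/q$. The ratio of the last number to $u_1^2$ tends to $\frac14$ as $\epsilon\to0$. Hence $|L'|\le\frac34+o(1)$, while $R'$ and $M'$ are $O(\epsilon)$. Finally $L(J)\subset[\beta,0)$, $R(J)\subset(0,u_1]$ and $M(J)=[u_2,u_3]$.
\end{proof}

At $p_0$ the successive images of $[-\rho_0u_2,u_4]$ are
\[
[-a_0,\,u_4^2-a_0],\qquad[-a_1,\,u_4-u_3],\qquad[-\rho_0u_2,\,u_4],
\]
and $F$ maps its endpoints to the interior points $\beta$ and $u_3$. So we can fix intervals $K_i$, slightly larger than these, with $f_i(K_i)\subset\operatorname{int}K_{i+1}$. The branches
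\[
V_0=\id,\qquad V_1=b_0^+,\qquad V_2=b_0^+b_1^-
\]
map a neighborhood of $0\in X_i$ into $J$. Indeed, $V_1(0)^2=a_0$, and $V_2(0)^2=a_0-a_1/q=(u_4-u_3)/q$ lies in $(0,a_0)$.

Fix a thin convex complex neighborhood $U$ of $J$. For all triples near $p_0$ the maps $L,R,M$ are univalent contractions of $U$ into a compact subset of $U$. A {\it word} $\gamma$ is a composition of them. It has a unique fixed point, where we write $\gamma'=1/\mu_\gamma$ and $\chi_\gamma=\log|\mu_\gamma|$. The linearizing coordinate $\LL_\gamma$, with $\LL_\gamma\circ\gamma=\LL_\gamma/\mu_\gamma$, is univalent on $U$. The fixed point of $R$ is denoted by $\alpha$. Note that $\mu_R<-1$.

\begin{lem}\label{span}
At $p_0$ the forms $dh_0,dh_1,dh_2$ are independent on $E$. Together with $d\chi_L,d\chi_R,d\chi_M$ they span $E^*$.
\end{lem}

\begin{proof}
Allow the $\dot g_i$ to be arbitrary quadratic polynomials. This adds to $E$ the three variations which come from rescaling the $X_i$. All six forms vanish on these.

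Consider first the variations with $\dot g_0=0$ and $\dot T=0$. They do not change $L,R,M$ or $h_1$. If $\dot g_1(z)=k_0+k_1z+k_2z^2$, then
\[
\dot g_2=k_0/\delta-k_1g_2+\delta k_2g_2^2,\qquad \dot T_+=(1+1/\delta)k_0+(1+\delta)k_2g_2^2 .
\]
The coefficient $k_1$ corresponds to rescaling $X_2$. We have $\dot h_0=-\dot T_+(u_3)/q$. If this vanishes, then $S(u_3)$ does not move and $\dot h_2=k_0/\delta$. Since $g_2(u_3)\neq0$, the map $(k_0,k_2)\mapsto(\dot h_0,\dot h_2)$ is an isomorphism. As $dh_1\ne0$, this proves the first statement. For the second it remains to show that a variation killed by all six forms satisfies $\dot g_0=\dot T=0$, up to rescalings.

Let $Y=g_0(-T/q)$. This is an affine function with a zero $x_0>u_3$. The fixed points of $L$ and $R$ solve $P_0(x)=Y(x)$, and their multipliers are $P_0'/Y'=2(x-x_0)/x$. Put $y=x-2x_0$ and $\dot Y=y_0+y_1y+y_2y^2$. At either fixed point
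\[
Y'\dot\chi=\dot Y/y-\dot Y'=(y_0-y_2y^2)/y .
\]
The two values of $y$ are negative and distinct, so $y_0=y_2=0$. The variation $\dot Y=y$ comes from rescaling $X_0$. Hence we may assume that $\dot Y=0$ and, rescaling $X_1$, that $\dot g_0(z)=m_0+m_2z^2$. Then $\dot T=qm_0+m_2T^2/q$, and the variation of $M^2=g_0\circ T$ is
\[
n_0+n_2T^2,\qquad n_0=(1+q)m_0,\quad n_2=(1+1/q)m_2 .
\]
Now $\dot h_1=qm_0-r\dot u_2$ and $2u_2\dot u_2=n_0+n_2T(\beta)^2$. Moreover $T(\beta)=r(u_2-u_1)$, and $qm_0=n_0r/(u_1+u_2)$ because $H_1=0$. So $\dot h_1=0$ gives
\[
n_0=n_2r^2(u_2^2-u_1^2).
\]
With $t=T(u_3)=ru_2+\delta u_3=u_3^2-a_0$, the equation $\dot\chi_M=0$ reads
\[
n_0+n_2t^2=2n_2tu_3(2u_3-\delta).
\]
But $r^2(u_2^2-u_1^2)+t^2<2t^2<2tu_3(2u_3-\delta)$. Hence $n_0=n_2=0$.
\end{proof}

\begin{lem}\label{nonaffine}
For standard triples near $p_0$ and $\omega\in\{L,R\}$, the function $\LL_\omega\circ R$ is not an affine function of $\LL_\omega\circ L$.
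\end{lem}

\begin{proof}
Recall that $L=-\rho_0R$. An affine relation would give $\LL_\omega(x)=k+k'\LL_\omega(-\rho_0x)$ on $R(J)$, and by analytic continuation near $0$. The linear terms give $k'=-1/\rho_0$. Since $\rho_0>1$, all higher Taylor coefficients vanish. Then $\LL_\omega$, and hence $\omega$, is affine, which is false.
\end{proof}

Let $\Sigma=\{h_0=h_1=h_2=\xi h_0=0\}\subset\R^9$ and $\Sigma_0=\Sigma\cap\{\ell_1=\ell_2=1\}$. For a word $\gamma$ put $\varphi_\gamma=\xi\chi_\gamma/\xi\chi_L$.

\begin{lem}\label{rank}
Arbitrarily close to $p_0$ there is a point of $\Sigma_0$ at which three of the functions $\varphi_\gamma$ are coordinates on $\Sigma_0$.
\end{lem}

\begin{proof}
On $\Sigma_0$ we may rescale $X_0$, by a factor depending only on $\rho$ and $\ell$, so that $R(x)=(A-x)^{1/\ell_0}$. The field $\xi$ changes only $A$. A direct calculation gives
\begin{equation}\label{mult}
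|\mu_\omega|\,|\ell_0-\mu_\omega|^{\ell_0-1}=\ell_0^{\ell_0}A^{\ell_0-1}e_\omega^{-\ell_0},\qquad e_L=\rho_0,\quad e_R=1,
\end{equation}
and therefore
\begin{equation}\label{dmult}
A\,\partial_A\chi_\omega=\frac{(\ell_0-1)(\mu_\omega-\ell_0)}{\ell_0(\mu_\omega-1)}\ne0 .
\end{equation}
By Lemma \ref{model}(2), $(\ell_0,\rho_0,A)$ are coordinates on $\Sigma_0$. For words in $L$ and $R$ we have $\varphi_\gamma=\partial_A\chi_\gamma/\partial_A\chi_L$.

Let $\{\omega,\omega'\}=\{L,R\}$, $\mu=\mu_\omega$ and $\Theta=\LL_\omega\circ\omega'\circ\LL_\omega^{-1}$. In the linearizing coordinate the fixed point of $\omega^n\omega'$ solves $t=\mu^{-n}\Theta(t)$, and $\Theta(0)\ne0$. Thus
\[
\chi_{\omega^n\omega'}=n\chi_\omega-\log|\Theta'(t)|=n\chi_\omega+\sum_{j\ge0}C_j\mu^{-nj},
\]
where the series converges for large $n$ and is analytic in the parameters. By Lemma \ref{nonaffine}, $\Theta$ is not affine. So there is a least $j\ge1$ with $C_j\not\equiv0$. Where $C_j\ne0$, the second difference of the sequence $n\mapsto\varphi_{\omega^n\omega'}$ is asymptotic to a nonzero multiple of $n\mu^{-nj}$. Hence, on an open dense set, the $\varphi_\gamma$ determine $\mu_L$ and $\mu_R$. By \eqref{dmult}, $\varphi_R$ then determines $\ell_0$, and \eqref{mult} determines $A$ and $\rho_0$.

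If the lemma were false, the $d\varphi_\gamma$ would have constant rank less than three on an open subset of this set. Then all the $\varphi_\gamma$ would be constant along a curve, a contradiction.
\end{proof}

The following lemma allows us to add a multiple of $dh_j$ to $dh_0$. The critical orbit of $f_0$ first stays near $\alpha$ for $n$ steps. It then passes close to the turning point of $f_j$, and follows that critical orbit back to $\alpha$, where it stays for $m$ steps.

\begin{lem}\label{balance}
Let $j\in\{1,2\}$. Suppose that $h_0$ and $h_j$ are any landing functions for $f_0$ and $f_j$, based at $\alpha$, which vanish at a point $p$ near $p_0$ with $\ell_j>1$. Let $e$ be an analytic vector field in the $a$--space with $eh_j=1$, and let $Z$ be a small neighborhood of $p$ in the hypersurface $\{h_j=0\}$ of the $(p,\kappa)$--space. For all large $n$, and all large $m$ of the appropriate parity, there is a landing function $h_0^{n,m}$ for $f_0$, based at $\alpha$ and defined near $Z$, such that on $Z$
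\[
h_0^{n,m}=h_0+o(1),
\]
\[
eh_0^{n,m}=eh_0+o(1)+(-1)^n|\mu_R|^{m(1-1/\ell_j)-n}\,(C+o(1)).
\]
Here $C$ is an analytic function without zeros. The error terms tend to zero with all derivatives along $Z$ as $n,m\to\infty$.
\end{lem}

\begin{proof}
Write $h_i=g_i(B_i(\alpha))$ and put $y_m=g_j(B_jR^mL(\alpha))$. Since $L(\alpha)\ne\alpha$, on $Z$ we have
\[
y_m=\mu_R^{-m}(C_1+o(1)),\qquad ey_m=1+o(1),
\]
with $C_1\ne0$. Choose the parity of $m$ so that $y_m>0$. Then
\[
h_0^{n,m}=g_0\bigl(B_0R^nV_j\,b_j^+B_jR^mL(\alpha)\bigr)=H_n(y_m^{1/\ell_j}),\qquad H_n=g_0B_0R^nV_j,
\]
is a landing function. The functions $H_n(t)$ converge to $h_0$, uniformly for complex parameters near $p$ and small $t$. Moreover, $H_n'(t)=\mu_R^{-n}(C_2+o(1))$ with $C_2\ne0$ as $n\to\infty$ and $t\to0$. The chain rule gives both formulas. The estimates hold on a fixed complexification of $Z$, on which $y_m^{1/\ell_j}$ is holomorphic. Hence they may be differentiated along $Z$.
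\end{proof}

Given linear combinations $\Lambda_0,\Lambda_1,\Lambda_2$ of the $\chi_\gamma$, with constant coefficients, define the functions $\tau_i$ by
\begin{equation}\label{tau}
\ell_i\tau_i-\tau_{i+1}=\Lambda_i .
\end{equation}
Given also landing functions $h_i$ and an index $\iota$, let
\[
\Omega(p)=\frac{\partial(h_0,h_1,h_2,\tau_{\iota+1},\tau_{\iota+2},\tau_\iota)}{\partial(a_0,a_1,a_2,\kappa_\iota,\kappa_{\iota+1},\kappa_{\iota+2})}\bigg|_{\kappa=0},
\]
and let $\Delta_1,\dots,\Delta_6$ be the leading principal minors of this matrix.

\begin{prop}\label{degenerate}
Arbitrarily close to $p_0$ there is a point $p_*$, with all $\ell_i>1$, for which the following holds. There are landing functions $h_i$ based at $\alpha$, a finite set of words $\Gamma\supset\{L,R\}$, combinations $\Lambda_i=\sum_{\gamma\in\Gamma}\lambda_{i\gamma}\chi_\gamma$ with $\lambda_{i\gamma}>0$, and an index $\iota$, such that
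\begin{enumerate}
\item at $p_*$ we have $\sum(\ell_i-1)\tau_i<2\tau_{\iota+1}$ and
\[
\ell_0\tau_0>\ell_1\tau_1>\ell_2\tau_2,\qquad 0<\tau_{\iota+1}<\tau_{\iota+2}<\tau_\iota<2\tau_{\iota+1};
\]
\item $p_*$ is a nondegenerate zero of $(h_0,h_1,h_2,\Delta_1,\dots,\Delta_6):\R^9\to\R^9$.
\end{enumerate}
\end{prop}

\begin{proof}
The proof has four parts. In the first part we choose the $\Lambda_i$. By Lemmas \ref{model} and \ref{rank} there is $p_1\in\Sigma$ near $p_0$, with $\ell_1>\ell_2>1$, at which
\begin{equation}\label{coords}
h_0,\ h_1,\ h_2,\ \xi h_0,\ \ell_1,\ \ell_2
\end{equation}
and some $\varphi_{\gamma_1},\varphi_{\gamma_2},\varphi_{\gamma_3}$ are coordinates. Lemma \ref{model}(1) and Lemma \ref{span} still hold at $p_1$. Let $\Gamma=\{L,R,M,\gamma_1,\gamma_2,\gamma_3\}$. Let $\mathcal H$ be the space of combinations $t=\sum_\Gamma t_\gamma\chi_\gamma$ with $\xi t(p_1)=0$. Since $\xi\chi_L>0>\xi\chi_M$, it contains an element $t^*$ with positive coefficients and $t^*(p_1)=1$.

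For $t\in\mathcal H$ we have $d(\xi t)=\xi\chi_L\sum t_\gamma\,d\varphi_\gamma$ at $p_1$. As $\varphi_L=1$, the coefficients $t_\gamma$ with $\gamma\ne L$ can be chosen freely. Hence a generic $(t_0,t_1,t_2)\in\mathcal H^3$ has the following property.
\begin{itemize}
\item[(a)] The functions \eqref{coords} and $\xi t_0,\xi t_1,\xi t_2$ are coordinates at $p_1$.
\end{itemize}
Let $W=E\cap\ker dh_1\cap\ker dh_2$. The projection identifies $W/\R\xi$ with the space of variations of $\kappa$. By Lemma \ref{span}, the form $dh_0$ is nonzero on this quotient, and together with the $dt$, $t\in\mathcal H$, it spans the dual. Choose $\iota$ so that $dh_0$ is nonzero on the basis vector $\kappa_\iota$. Then a generic $(t_0,t_1,t_2)$ also satisfies
\begin{itemize}
\item[(b)] The matrix of $dh_0,dt_{\iota+1},dt_{\iota+2}$ on $W/\R\xi$, in the basis $\kappa_\iota,\kappa_{\iota+1},\kappa_{\iota+2}$, has nonzero leading principal minors.
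\end{itemize}
Choose such $t_i$ very close to $t^*$, with $t_{\iota+1}<t_{\iota+2}<t_\iota$ at $p_1$. Put $\Lambda_i=\ell_i(p_1)t_i-t_{i+1}$. The coefficients of $\Lambda_i$ are positive because $\ell_i(p_1)>1$. At $p_1$ we have $\tau_i=t_i$, and $d\tau_i=dt_i$ on $E$. Statement (1) holds because $\sum(\ell_i-1)$ is close to $1$. From now on the base point moves arbitrarily little, so that (1) persists.

In the second part we base the landing functions at $\alpha$. Each of them has the form $g_i(B(x))$, where $x$ is the fixed point of $\omega=L$ or $\omega=M$. The landing functions $g_i(B\omega^k(\alpha))$ converge to it on a complex neighborhood of $p_1$. Replace $h_i$ by one of these, with $k$ large, and redefine $\xi$ accordingly. By (a), the equations
\[
h_1=h_2=\xi\Lambda_0=\xi\Lambda_1=\xi\Lambda_2=0
\]
define a four-dimensional manifold $\mathcal M\subset\R^9$, on which $(h_0,\xi h_0,\ell_1,\ell_2)$ are coordinates. Move the base point to a nearby point of $\mathcal M$ with $h_0=\xi h_0=0$. From now on only $h_0$ will change, so $\xi$ and $\mathcal M$ stay fixed.

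In the third part we make $dh_0$ vanish on the whole $a$--space. Define vector fields $e_1,e_2$ in the $a$--space by $e_jh_l=\delta_{jl}$ for $l=1,2$ and $e_ja_2=0$. By Lemma \ref{model}(1), $e_1h_0$ and $e_2h_0$ are nonzero at the base point.

Apply Lemma \ref{balance} with $j=1$ and $e=e_1$. Let $\ell_1^*,\ell_2^*$ be the exponents at the base point, and take
\[
n=\lfloor m(1-1/\ell_1^*)\rfloor\quad\text{or}\quad n=\lfloor m(1-1/\ell_1^*)\rfloor+1,
\]
so that the last term in the formula for $e_1h_0^{n,m}$ has the sign of $-e_1h_0$. The fields $\xi$ and $e_2$ are tangent to $\{h_1=0\}$. Hence on $\mathcal M$ the functions $h_0^{n,m}$, $\xi h_0^{n,m}$ and $e_2h_0^{n,m}$ converge in $C^1$ to $h_0$, $\xi h_0$ and $e_2h_0$. In particular the curves
\[
\mathcal M\cap\{h_0^{n,m}=\xi h_0^{n,m}=0,\ \ell_2=\ell_2^*\},
\]
parametrized by $\ell_1$, converge in $C^1$. Along them the last term has absolute value
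\[
\exp\bigl(m(1/\ell_1^*-1/\ell_1)\log|\mu_R|+O(1)\bigr),
\]
where $O(1)$ is bounded in $C^1$. So $e_1h_0^{n,m}$ has a zero within distance $O(1/m)$ of $\ell_1^*$, and its derivative there is of order $m$. Fix a large $m$, replace $h_0$ by $h_0^{n,m}$, and move the base point to this zero. Now $(h_0,\xi h_0,e_1h_0,\ell_2)$ are coordinates on $\mathcal M$, and still $e_2h_0\ne0$.

Repeat the argument with $j=2$, along the curves $\mathcal M\cap\{h_0^{n,m}=\xi h_0^{n,m}=e_1h_0^{n,m}=0\}$, parametrized by $\ell_2$. We obtain a landing function $h_0$ and a nondegenerate zero $p_*$ of $(h_0,\xi h_0,e_1h_0,e_2h_0)$ on $\mathcal M$. Both modifications change the restriction of $dh_0$ to $W$ arbitrarily little. So (b) holds at $p_*$, with $\tau_i$ in place of $t_i$.

The fourth part is linear algebra. Put
\[
(y_1,\dots,y_6)=(\partial_{a_0}h_0,\ \partial_{a_1}h_0,\ \partial_{a_2}h_0,\ \xi\tau_{\iota+1},\ \xi\tau_{\iota+2},\ \xi\tau_\iota).
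\]
We have shown that $p_*$ is a nondegenerate zero of $(h,y)$. We claim that
\[
\Delta_k=\sum_{j\le k}C_{kj}\,y_j
\]
with analytic coefficients and $C_{kk}(p_*)\ne0$. This implies (2). For $k\le3$ expand along the first row. Up to sign, the $C_{kk}$ are $1$, $\partial h_1/\partial a_0$ and $\det\partial(h_1,h_2)/\partial(a_0,a_1)$. The last one is nonzero because $\xi a_2=1$. For $k\ge4$ replace the third column by the derivatives along $\xi$. This does not change $\Delta_k$, and the new column is $(\xi h_0,0,0,y_4,\dots,y_k)$, where $\xi h_0$ is a combination of $y_1,y_2,y_3$. Expand along it. Up to sign, $C_{kk}$ is $C_{33}$ times the minor of order $k-3$ in (b).
\end{proof}

\section{The Construction of the Example}\label{construc}

In this section we fix the data of Proposition \ref{degenerate} and write $h_i=g_i(B_i(\alpha))$. Denote the nonlinearity of a map $b$ by $Nb=b''/b'$.

For each $i$ there is a word $W_i$ such that, at $p_*$,
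\[
k_i=N(\LL_L\circ W_i\circ V_{i+1})(0)\ne0 .
\]
Otherwise, comparing the words $LW$ and $RW$, we would find that $N(\LL_L\circ L)$ and $N(\LL_L\circ R)$ agree at all the points $WV_{i+1}(0)$. There are infinitely many of them, in a compact subset of $U$. This contradicts Lemma \ref{nonaffine}.

For large $n$ put $n_{i\gamma}=\lfloor n\lambda_{i\gamma}\rfloor$ and define the renormalization $\opR$ by the branches
\[
\mathbf B_i=B_i\circ R^{\,n_{iR}+\epsilon_i}\circ\prod_{\gamma\in\Gamma\setminus\{L,R\}}\gamma^{n_{i\gamma}}\circ L^{n_{iL}}\circ W_i\circ V_{i+1}.
\]
The product is a composition in any fixed order, and $\epsilon_i\in\{0,1\}$ is chosen so that $G_i'(0)$ has the sign $\sigma_i$.

Consider first the triples with $\psi_i=\id$ and
\[
g_i(z)=a_i+\sigma_iz+\eta_i(z),\qquad \eta_i(0)=\eta_i'(0)=0,
\]
where the {\it tail} $\eta=(\eta_i)$ is bounded and holomorphic on a large disk about $0$ containing the $K_i$. Let $D_i=\log|G_i'|$. Absolute values are continued analytically to complex parameters. The words are uniform contractions of $U$. So there is a complex neighborhood of $(p,\eta)=(p_*,0)$, independent of $n$, on which the following holds. The $G_i$ are holomorphic on a fixed disk about $0$, the $D_i'$ are bounded there, and uniformly as $n\to\infty$
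\begin{equation}\label{asym}
G_i(0)\to h_i,\qquad D_i(0)=-n\Lambda_i+O(1),\qquad D_i'(0)\to k_i .
\end{equation}
By \eqref{scales} and \eqref{tau},
\begin{equation}\label{sasym}
\log s_i=-n\tau_i+O(1).
\end{equation}
By the Cauchy estimates, \eqref{asym} and \eqref{sasym} may be differentiated with respect to $a$ and $\kappa$. For real parameters the points $B_{i,j}(0)$, $j\ge1$, stay a definite distance away from the turning points and from the endpoints of the $K_l$.

Let $\mathcal X$ be the space of $v=(v_0,v_1,v_2)$ with $v_i\in C^3(K_{i+1})$ and $v_i'(0)=0$. Write $\mathcal X=E\oplus\mathcal X'$, where the elements of $\mathcal X'$ vanish at $0$ together with two derivatives. In the next lemma the dot denotes the variation produced by $\dot g=v$, at a real triple in the above neighborhood.

\begin{lem}\label{variation}
Uniformly in $n$ and in $\|v\|_{C^3}\le1$, we have $\dot G_i(0)=O(1)$ and $\dot D_i(0)=O(n)$. Moreover, $\dot D_i'$ and $\dot D_i''$ are $O(1)$ on $s_{i+1}K_{i+1}$.
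\end{lem}

\begin{proof}
Write $G_i=b_l\circ\dots\circ b_1$, where $l=O(n)$, $b_l=g_i$, and the other factors are elementary branches. Put $A_j=b_j\circ\dots\circ b_1$. There is $\vartheta<1$ such that the derivative of $b_j\circ\dots\circ b_{k+1}$ is $O(\vartheta^{j-k})$ on a disk of fixed radius about $A_k(0)$. The same then holds for its higher derivatives. The $b_j'$ are bounded away from zero and the $\dot b_j$ are bounded in $C^3$. The formula
\[
\dot A_j=\sum_{k\le j}(b_j\circ\dots\circ b_{k+1})'(A_k)\cdot\dot b_k(A_{k-1})
\]
shows that $\dot A_j=O(1)$, and that its first two derivatives are $O(j\vartheta^j)$. Finally,
\[
\dot D_i=\sum_{j\le l}\Bigl(\frac{\dot b_j'}{b_j'}(A_{j-1})+Nb_j(A_{j-1})\,\dot A_{j-1}\Bigr).
\]
The $j$th term is $O(1)$, and its first two derivatives are $O(j\vartheta^j)$.
\end{proof}

The following proposition is the key step. The derivative of $\opR$ is understood as the operator on $\mathcal X$ which sends $\dot g$ to the variation of $\hat g$, with $\rho$ and $\ell$ fixed.

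\begin{prop}\label{sink}
For all large $n$ the operator $\opR$ has an analytic fixed point, with $\psi_i=\id$ and arbitrarily close to $p_*$, at which its derivative has spectral radius at most $\frac12$.
\end{prop}

\begin{proof}
Fix a small closed real ball $\mathcal B$ about $p_*$. We may assume that on $\mathcal B$ the inequalities of Proposition \ref{degenerate}(1) hold, the $k_i$ do not vanish, and $p_*$ is the only zero of $(h,\Delta)$. All estimates below are uniform on $\mathcal B$.

By \eqref{ren}, with $s=s_{i+1}$,
\begin{equation}\label{ghat}
\hat g_i'(z)=\sigma_i\exp\bigl(D_i(sz)-D_i(0)\bigr).
\end{equation}
So the tail of $\hat g$ is exponentially small in $n$, on a fixed complex ball of tails $\eta$. By the Cauchy estimates the map from $\eta$ to the tail of $\hat g$ is a contraction on a smaller ball. Its fixed point $\eta_n(p)$ is real, continuous in $p$, and tends to zero. From now on everything is evaluated at $(p,\eta_n(p))$. This triple is fixed by $\opR$ if and only if
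\begin{equation}\label{fixed}
G_i(0)-a_is_i^{\ell_i}=0,\qquad i=0,1,2 .
\end{equation}
The left-hand sides converge to $h_i$.

Define an operator $A$ on $\mathcal X$ by
\[
\begin{aligned}
(Av)_i(0)&=s_i^{-\ell_i}\dot G_i(0)-a_i\ell_i\,\dot s_i/s_i,\\
(Av)_i'(z)&=\hat g_i'(z)\bigl(\dot D_i(sz)-\dot D_i(0)+szD_i'(sz)\,\dot s/s\bigr).
\end{aligned}
\]
When \eqref{fixed} holds, $A$ is the derivative of $\opR$. By Lemma \ref{variation} and \eqref{scales}, $\dot s_i/s_i=O(n)$. Therefore
\[
(Av)_i''(0)=\sigma_is\bigl(\dot D_i'(0)+D_i'(0)\,\dot s/s\bigr)=O(ns),\qquad (Av)_i'''=O(ns^2).
\]
Order the coordinates of $E$ as the columns of $\Omega$, and introduce the weights
\[
(w_1,\dots,w_7)=\bigl(s_0^{-\ell_0},\,s_1^{-\ell_1},\,s_2^{-\ell_2},\,ns_{\iota+1},\,ns_{\iota+2},\,ns_\iota,\,ns_{\iota+1}^2\bigr).
\]
By \eqref{sasym} and Proposition \ref{degenerate}(1),
\begin{equation}\label{weights}
w_{j+1}/w_j\to0\quad(1\le j\le6),\qquad w_1w_2\cdots w_7\to0 .
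\end{equation}
With $\mathbf w=\operatorname{diag}(w_1,\dots,w_6)$, the operator has the block form
\[
A=\begin{pmatrix}\mathbf wQ_{11}&\mathbf wQ_{12}\\ w_7Q_{21}&w_7Q_{22}\end{pmatrix}
\quad\text{on }E\oplus\mathcal X',
\]
where the $Q_{jl}$ are bounded uniformly in $n$. By \eqref{asym} and \eqref{sasym}, the first three rows of $Q_{11}$ converge to the $dh_i$, and the row of $\kappa_i$ converges to $-\frac12\sigma_ik_i\,d\tau_{i+1}$. So $Q_{11}$ converges to $\Omega$, with its rows multiplied by functions without zeros.

Let $Q(t)=Q_{11}+tQ_{12}(I-tQ_{22})^{-1}Q_{21}$. This $6\times6$ matrix is holomorphic and bounded on a fixed disk about $t=0$. Define the characteristic function
\[
d(z)=\det\bigl(I-z\mathbf wQ(zw_7)\bigr)=1+\sum_{k\ge1}d_kz^k .
\]
Taking the Schur complement, we see that for $|z|\le2$ the operator $I-zA$ is invertible whenever $d(z)\ne0$. Expanding in principal minors,
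\[
d(z)=\sum_{S\subset\{1,\dots,6\}}(-z)^{|S|}\,\Bigl(\prod_{j\in S}w_j\Bigr)\det Q_{S}(zw_7).
\]
The term of $S$ contributes $O\bigl((Cw_7)^{k-|S|}\prod_Sw_j\bigr)$ to $d_k$ when $|S|\le k$, for some constant $C$. By \eqref{weights}, for $k\le6$ the set $S=\{1,\dots,k\}$ dominates. Thus
\begin{equation}\label{low}
\frac{d_k}{w_1\cdots w_k}\to m_k\Delta_k,\qquad 1\le k\le6,
\end{equation}
where the $m_k$ are continuous functions without zeros. For the other coefficients we get
\begin{equation}\label{high}
\sum_{k\ge7}2^k|d_k|=O(w_1\cdots w_7)\to0 .
\end{equation}

For fixed $n$ the operators $Q_{jl}$ depend continuously on $p$ in the strong operator topology, so the $d_k$ are continuous. Consider the map $\mathcal B\to\R^9$ whose components are the left-hand sides of \eqref{fixed} and \eqref{low}. It converges uniformly to $(h_i,m_k\Delta_k)$, which has degree $\pm1$ by Proposition \ref{degenerate}(2). Hence it has a zero for all large $n$. This zero is a fixed point of $\opR$ with $d_1=\dots=d_6=0$. By \eqref{high}, $d(z)\ne0$ for $|z|\le2$.
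\end{proof}

Fix a large $n$, and denote the data of the fixed point by $(g^*,\rho^*,\ell^*)$. For an arbitrary triple of class $C^4$ put $v=g-g^*$ and
\[
\zeta=|\rho-\rho^*|+|\ell-\ell^*|+\max_{i,\ 2\le k\le4}\ \sup_{K_i\setminus\{0\}}|\psi_i^{(k)}| .
\]

\begin{prop}\label{trap}
The fixed point has arbitrarily small neighborhoods $\mathcal V$, in the space of all $C^4$ triples, with $\opR\mathcal V\subset\mathcal V$.
\end{prop}

\begin{proof}
By Proposition \ref{sink} there is an equivalent norm $|\cdot|$ on $\mathcal X$ with $|Av|\le\frac23|v|$. By \eqref{ren}, $\zeta$ does not increase under $\opR$. We claim that near the fixed point
\begin{align}
|\hat v|&\le\tfrac23|v|+C(\|v\|_{C^4}^2+\zeta),\label{weak}\\
\|\hat v\|_{C^4}&\le\tfrac12\|v\|_{C^4}+C(|v|+\zeta),\label{strong}
\end{align}
where $C$ may depend on $n$.

The map $\hat g_i$ is a rescaled composition of finitely many maps, evaluated away from the turning points. If $b,b_1$ are smooth and $u,u_1$ are small, then
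\[
(b+u)\circ(b_1+u_1)=b\circ b_1+(b'\circ b_1)u_1+u\circ b_1+O\bigl(\|u\|_{C^4}\|u_1\|_{C^3}+\|u_1\|_{C^3}^2\bigr)
\]
in $C^3$. Applying this repeatedly gives $\hat v=Av+O(\|v\|_{C^4}^2+\zeta)$ in $C^3$. This proves \eqref{weak}.

The same composition gives $|\hat v|=O(|v|+\zeta)$, so for \eqref{strong} it suffices to consider the fourth derivative. In the notation of the proof of Lemma \ref{variation}, and with $s=s_{i+1}$,
\[
\hat g_i^{(4)}(z)=s^3\hat g_i'(z)\sum_j\Bigl(\frac{g^{(4)}}{g'}(A_{j-1})\cdot(A_{j-1}')^3\Bigr)(sz)+\cdots .
\]
Here $g$ stands for the component of $g$ which occurs in $b_j$. The omitted terms contain at most three derivatives of $g$ and four of $\psi$. The sum of the absolute values of the coefficients of $g^{(4)}$ is $O(s^3)$, uniformly in $n$, and hence less than $\frac12$. Write $g^{(4)}=g^{*(4)}+v^{(4)}$. Since $g^*$ is smooth, everything except the terms with $v^{(4)}$ differs from its value at the fixed point by $O(|v|+\zeta)$. This proves \eqref{strong}.

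It follows that for small $\epsilon$ the set
\[
\mathcal V=\{\,|v|\le\epsilon,\ \|v\|_{C^4}\le4C\epsilon,\ \zeta\le\epsilon^2\,\}
\]
is mapped into itself.
\end{proof}

\begin{thm}\label{example}
For every $\ell$ close to $\ell^*$ there is a map $f\in\TT^\infty_\ell$ with a neighborhood in $\TT^4_\ell$ in which every map satisfies
\begin{itemize}
\item it is infinitely renormalizable, with the same stationary combinatorics,
\item its three turning points belong to one Cantor set, on which it is conjugate to an adding machine,
\item none of its turning points is attracted to a periodic orbit.
\end{itemize}
\end{thm}

\begin{proof}
For large $n$ and small $\epsilon$ the set $\mathcal V$ satisfies the assumptions of Lemma \ref{cantor}. Indeed, the $s_i$ are exponentially small, the $B_{i,j}'$ are bounded, and the points $B_{i,j}(0)$, $j\ge1$, stay away from the turning points and from the endpoints of the $K_l$.

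The triple with data $(g^*,\rho^*,\ell)$ and $\psi_i=\id$ lies in the interior of $\mathcal V$. Embed slightly enlarged copies of $K_0,K_1,K_2$ affinely into $(0,1)$, disjointly and in this order. Choose their orientations so that $f_0$ has a minimum, $f_1$ a maximum and $f_2$ a minimum. Extend the triple to a map $f$ of $[0,1]$ as follows. It decreases from $1$ into $K_1$ on the left of $K_0$. It increases from $K_1$ to $K_2$ in the first gap, decreases from $K_2$ to $K_0$ in the second gap, and increases to $1$ on the right of $K_2$. This can be done smoothly and with nonzero derivative. Then $f\in\TT^\infty_\ell$.

Let $\tilde f$ be close to $f$ in $\TT^4_\ell$, and center the coordinates at its turning points. Near these points $\tilde f=\phi\circ f\circ\psi$. Extend $\phi$ to a map close to the identity, and define $\psi$ on the rest of each half of the enlarged $K_i$ by the same equation. Then
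\[
\tilde f_i=(g_i^*\circ\phi^{-1})^{-1}\circ P_i\circ\psi .
\]
The two slopes $\psi'(0\pm)$ can be absorbed into $\rho_i$ and a constant factor of $g_i$. Rescaling the coordinates by factors close to $1$ restores the normalization $g_i'(0)=\sigma_i$. The resulting triple belongs to $\mathcal V$. The theorem follows from Proposition \ref{trap} and Lemma \ref{cantor}.
\end{proof}

The inclusion $\TT^k_\ell\subset\TT^4_\ell$ is continuous, so Theorem \ref{example} implies the Main Theorem.

\begin{rem}
Proposition \ref{sink} imposes two conditions for each turning point, one for its critical value and one for the nonlinearity of its return branch. A weakly symmetric turning point supplies two invariants, $\ell_i$ and $\rho_i$. A turning point with $\rho_i=1$ supplies only one. This is why the construction does not apply to maps with symmetric turning points.
\end{rem}

\end{document}
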